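\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\U{\mathrm{U}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\proofstep}[1]{\par\addvspace{\medskipamount}\textit{#1}\enspace\ignorespaces}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[mydef]{Theorem}
\newtheorem{proposition}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Surface groups and flexible Hilbert--Schmidt stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

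\begin{abstract}
We prove that the fundamental group of a closed orientable surface of genus at least two is flexibly stable in the normalised Hilbert--Schmidt norm. That is, unitary matrices which almost satisfy the surface relation are close to an exact solution of almost the same size. The proof has a parallel in the study of hyperfinite modules: at a small cost in dimension, the given object is made perpendicular to a simple one.
\end{abstract}

\maketitle

\section{Introduction}

Flexible stability, in the sense of Becker and Lubotzky \cite{BL20}, allows an approximate representation of a group to be enlarged slightly before it is corrected. We recall the notion for the surface group
\[\Gamma_g=\Big\langle a_1,b_1,\dots,a_g,b_g \;\Big|\; R=\prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}\Big\rangle,\]
writing $\|X\|_2=(\tr X^*X)^{1/2}$ for the unnormalised Hilbert--Schmidt norm.

\begin{mydef}
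A \textbf{tuple} of size $n$ is an element $y=(y_j)=(a_1,b_1,\dots,a_g,b_g)$ of $\U(n)^{2g}$. An \textbf{$\eps$-correction} of $y$ is a tuple $y'$ of size $N$, where $n\le N\le(1+\eps)n$, such that
\[R(y')=1\qquad\text{and}\qquad \|y'_j-y_j\oplus1_{N-n}\|_2\le\eps\sqrt n\quad\text{for all }j.\]
The group $\Gamma_g$ is \textbf{flexibly Hilbert--Schmidt stable} if for every $\eps>0$ there is a $\delta>0$ such that every tuple $y$, of any size $n$, with $\|R(y)-1\|_2\le\delta\sqrt n$ has an $\eps$-correction.
\end{mydef}

For $g=1$ this holds even with $N=n$; see \cite{Gle10}, and \cite{BK26} for recent estimates. Hadwin and Shulman \cite{HS18} extended this to one-relator groups with non-trivial centre, a class which contains no $\Gamma_g$ with $g\ge2$. In the operator norm, surface groups are not stable \cite{Voi83,Kaz82}, although $\Gamma_1$ is flexibly stable \cite{LS26}. For permutations, Lazarovich, Levit and Minsky \cite{LLM25} proved flexible stability in every genus $g\ge2$.

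The Hilbert--Schmidt counterpart of their theorem has, as far as we know, remained open. The closest result known to us is the very flexible stability obtained by Fournier-Facio and Willett \cite{FW26}. There $N$ is unrestricted, and only a compression of $y'$ has to be close to $y$. We settle the flexible question.

\begin{maintheorem}
For every $g\ge2$, the group $\Gamma_g$ is flexibly Hilbert--Schmidt stable.
\end{maintheorem}

We do not prove that one can take $N=n$, and we obtain no explicit $\delta$.

Our argument has a parallel in Eckert's proof \cite{Eck18} that modules over tame path algebras are hyperfinite in the sense of Elek \cite{Ele17}. Eckert gives up a small part of the dimension in order to move a module into the perpendicular category of a simple regular module, which he finds by counting in a tube. Both halves of this idea have analogues here, though we use none of his theorems. Gluing the surface along one curve is a tame problem about a pair of matrices, and it is solved by cutting into boundedly many pieces at a small cost in dimension. A count then produces a small irreducible representation to which the given tuple is perpendicular, in a quantitative sense. We choose this representation on the wild side, as an expander, and attach it so that the whole tuple becomes an expander.

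Section~\ref{sec:flat} contains general facts on corrections and the cutting argument. In Section~\ref{sec:perp} we construct and attach the perpendicular expander. Section~\ref{sec:expander} treats the case of expanders, and Section~\ref{sec:main} reduces the Main Theorem to that case.

\section{Corrections and flatness}\label{sec:flat}

Fix $g\ge2$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm, $\tau$ for the normalised trace and $[X,Y]=XY-YX$. The orthogonal projection onto a subspace $S$ is $P_S$, and $\log$ is the principal branch.

\begin{mydef}
Let $0\le f<2$. A tuple $y$ is \textbf{$f$-flat} if $\|R(y)-1\|\le f$ and $\tr\log R(y)=0$.
\end{mydef}

\begin{remark}
Since $\det R(y)=1$, the number $\tr\log R(y)$ lies in $2\pi i\Z$. It is therefore constant along any path of tuples on which $\|R(y)-1\|<2$. This is the winding number obstruction of \cite{Kaz82,EL89}.
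\end{remark}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Limits of sequences, and the phrase ``almost all'', refer to $\omega$. An \textbf{asymptotic representation} is a sequence of tuples $y^\nu$ of sizes $n_\nu\to\infty$ with $\|R(y^\nu)-1\|_2=o(\sqrt{n_\nu})$. It is \textbf{correctable} if, for every $\eps>0$, almost all $y^\nu$ have an $\eps$-correction.

Two asymptotic representations are \textbf{equivalent} if the ratio of their sizes tends to $1$ and, after padding by identity blocks, their entries differ by $o(\sqrt{n_\nu})$ in $\|\cdot\|_2$. Correctability is preserved by equivalence, by unitary conjugation and by forming the direct sum of two sequences.

The next lemma is the cutting argument. Its use of a small block with evenly spread spectrum goes back to the Weyl--von Neumann--Berg theorem \cite{Ber71}.

\begin{lemma}\label{lem:cut}
Let $L\ge8$ be an integer and let $x,z\in\U(n)$ satisfy $\det x=\det z$ and $\|x-z\|_2\le\delta\sqrt n$. Then there are a unitary matrix $\rho$ of size at most $2L^2\delta n$ and a unitary $u$ with $\|u-1\|_2^2\le3L^2\delta n$ such that $x'=u(x\oplus\rho)u^*$ and $z'=z\oplus\rho$ satisfy
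\[\|x'-z'\|\le3\pi/L,\qquad\tr\log(x'^{-1}z')=0.\]
\end{lemma}

\begin{proof}
\proofstep{Cutting the spectrum.}
Choose orthonormal eigenbases $(e_p)$ of $x$ and $(f_q)$ of $z$. The matrix $\mu_{pq}=|\langle e_p,f_q\rangle|^2$ is doubly stochastic. Let $d_{pq}$ be the arc distance between the eigenvalues belonging to $e_p$ and $f_q$. Then $\sum\mu_{pq}d_{pq}^2\le(\pi/2)^2\|x-z\|_2^2$, and so $\sum\mu_{pq}d_{pq}\le\frac\pi2\delta n$.

Starting at $e^{i\theta}$, divide the circle into consecutive half-open arcs $I_1,\dots,I_L$ of equal length, with midpoints $\zeta_j$. Let $\sigma$ be the sum of the $\mu_{pq}$ over the pairs whose eigenvalues lie in different arcs. For uniformly random $\theta$, a pair is separated with probability at most $Ld_{pq}/2\pi$. We may thus fix $\theta$ with $\sigma\le L\delta n/4$.

Let $P_j$ and $Q_j$ be the spectral projections of $x$ and $z$ for $I_j$, of ranks $n_j$ and $n'_j$. Then
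\[\sum_j|n_j-n'_j|\le\sum_j\|P_j-Q_j\|_2^2=2\sigma.\]
Let $\alpha_p$ and $\beta_q$ be the arguments in $[\theta,\theta+2\pi)$ of the eigenvalues of $x$ and $z$. As the determinants agree, there is an integer $\ell$ with
\[2\pi\ell=\sum_q\beta_q-\sum_p\alpha_p=\sum_{p,q}\mu_{pq}(\beta_q-\alpha_p).\]
Separated pairs contribute at most $2\pi\sigma$ in absolute value, and the other pairs at most $\frac\pi2\delta n$. Hence $|\ell|\le L\delta n/2$.

\proofstep{Balancing the ranks.}
Put $t_0=-\ell$ and $t_j=t_{j-1}+n_j-n'_j$. Then $t_L=t_0$ and $|t_j|\le L\delta n$. Let $m=2\max|t_j|$ and $\rho=\bigoplus_{j=1}^L\zeta_j1_m$.

Give the basis vectors in the $j$-th block of $\rho$ the label $j$, and then relabel some of them, reading indices modulo $L$. If $t_j>0$, then $t_j$ vectors of block $j$ receive the label $j+1$. If $t_j<0$, then $|t_j|$ vectors of block $j+1$ receive the label $j$. By the choice of $m$, no vector needs to be relabelled twice.

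Let $\tilde P_j$ be the sum of $P_j$ and the projection onto the vectors now labelled $j$. Let $\tilde Q_j$ be the sum of $Q_j$ and the projection onto block $j$. Both have rank $n'_j+m$, and
\[\sum_j\|\tilde P_j-\tilde Q_j\|_2^2\le2\sigma+2\sum_{j=1}^L|t_j|\le3L^2\delta n.\]
By polar decomposition there is a unitary $u$ with $u\tilde P_ju^*=\tilde Q_j$ and $\tilde Q_j\tilde P_j=u|\tilde Q_j\tilde P_j|$ for all $j$. Then $\tr(u\tilde P_j)=\tr|\tilde Q_j\tilde P_j|\ge\tr(\tilde P_j\tilde Q_j)$. Summing over $j$ gives $\|u-1\|_2^2\le\sum_j\|\tilde P_j-\tilde Q_j\|_2^2$.

\proofstep{The two conclusions.}
Both $x'$ and $z'$ commute with $\tilde Q_j$. On its range they have the form $\zeta_je^{iA_j}$ and $\zeta_je^{iB_j}$, with Hermitian $A_j,B_j$ satisfying $\|A_j\|\le2\pi/L$ and $\|B_j\|\le\pi/L$. This gives $\|x'-z'\|\le3\pi/L$. By continuity along the paths $e^{-isA_j}e^{isB_j}$, $0\le s\le1$, we also get
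\[\tr\log(x'^{-1}z')=i\sum_j\big(\tr(\theta_j+B_j)-\tr(\theta_j+A_j)\big),\]
where $\theta_j\in[\theta,\theta+2\pi)$ is the argument of $\zeta_j$.

The eigenvalues of the $\theta_j+B_j$ are the arguments in $[\theta,\theta+2\pi)$ of the eigenvalues of $z\oplus\rho$. The same holds for the $\theta_j+A_j$ and $x\oplus\rho$, except for the $|t_0|$ vectors relabelled across $e^{i\theta}$. These change the sum of the arguments by $-2\pi t_0$. Therefore $\tr\log(x'^{-1}z')=2\pi i(\ell+t_0)=0$.
\end{proof}

\begin{proposition}\label{prop:flat}
Every asymptotic representation is equivalent to one whose terms are $f_\nu$-flat with $f_\nu\to0$.
\end{proposition}

\begin{proof}
Let $y$ be a tuple with $\|R(y)-1\|_2\le\delta\sqrt n$, where $\delta>0$ is small. Put
\[x=b_1a_1b_1^{-1},\qquad z=\Big(\prod_{i=2}^ga_ib_ia_i^{-1}b_i^{-1}\Big)a_1.\]
Then $R(y)=a_1x^{-1}za_1^{-1}$, so Lemma~\ref{lem:cut} applies with $L=\lceil\delta^{-1/4}\rceil$. Replace $a_1$ by $a_1\oplus\rho$ and $b_1$ by $u(b_1\oplus1)$, and pad the other entries by identity blocks. The new value of $R$ is conjugate to $x'^{-1}z'$, so the new tuple is $3\pi/L$-flat. As $\delta\to0$, both $1/L$ and $L^2\delta$ tend to zero.
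\end{proof}

\section{Perpendicular expanders}\label{sec:perp}

For a finite family $y=(y_j)$ of unitary matrices of the same size, put $\partial_y(X)=\max_j\|[y_j,X]\|_2$.

\begin{mydef}
The family $y$ is a \textbf{$\Lambda$-expander}, where $\Lambda\ge1$, if
\[\|X-\tau(X)1\|_2\le\Lambda\,\partial_y(X)\quad\text{for all Hermitian }X.\]
A subspace $S$ is \textbf{$C$-covering} for $y$ if
\[\|X\|_2\le C\big(\|XP_S\|_2+\partial_y(X)\big)\quad\text{for all Hermitian }X.\]
\end{mydef}

We use the existence of quantum expanders \cite{Has07,Pis14}: there are constants $t$ and $\kappa_0$ such that, for every $k$, some family $u_1,\dots,u_t\in\U(k)$ is a $\kappa_0$-expander. (The cited results cover all large $k$, and for each of the remaining $k$ any irreducible family will do.) Put $d=2t+4$.

\begin{lemma}\label{lem:pair}
There is a constant $\kappa$ with the following property. For every $k$ and every $u\in\U(k)$, there is a $\kappa$-expander $(A,D)$ in $\U(dk)$ such that $u$ is a direct summand of $A$.
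\end{lemma}

\begin{proof}
Index the blocks of $\C^{dk}=\bigoplus\C^k$ by $\Z/d$, and let $D$ be the cyclic shift of the blocks. Let $A$ be block diagonal, with $A_0=-1$, with $A_1=\dots=A_{t+2}=1$, and with remaining blocks $u,u_1,\dots,u_t$.

Let $X$ be Hermitian and $\eta=\partial_{(A,D)}(X)$. The average $X'$ of the matrices $D^jXD^{-j}$ satisfies $\|X-X'\|_2\le d\eta$, whence $\|[A,X']\|_2\le(2d+1)\eta$. The $(i,j)$ block of $X'$ depends only on $i-j$; call it $X_{i-j}$.

For $1\le i\le d/2$, the blocks $(i,0)$ and $(0,i)$ of $[A,X']$ are $2X_i$ and $-2X_{-i}$. Thus $\|X_i\|_2\le(2d+1)\eta$ for all $i\ne0$. The diagonal blocks of $[A,X']$ include every $[u_l,X_0]$, so $X_0$ is within $\kappa_0(2d+1)\eta$ of a scalar. Hence $X$ is within a constant multiple of $\eta$ of a scalar.
\end{proof}

Setting
\begin{equation}\label{eq:K}
a_1\mapsto A,\qquad b_1\mapsto1,\qquad a_2\mapsto\lambda1,\qquad b_2\mapsto D,
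\end{equation}
and sending all other generators to $1$, gives a representation of $\Gamma_g$ for each $\lambda$ on the unit circle. This circle of irreducible representations plays the part of the tube in \cite{Eck18}. A count shows that one of its members admits no approximate homomorphism to a given tuple.

\begin{lemma}\label{lem:perp}
Let $0<\eps<1$, let $y$ be a tuple on $V=\C^n$, and let $(A,D)$ be a $\kappa$-expander on a space $K$ with $\dim K\ge2\eps n$. Then there is a $\lambda$ with $|\lambda|=1$ such that every linear map $Y\colon K\to V$ satisfies
\[\|Y\|_2\le(2/\eps+4\kappa)\max\big\{\|a_1Y-YA\|_2,\ \|a_2Y-\lambda Y\|_2,\ \|b_2Y-YD\|_2\big\}.\]
\end{lemma}

\begin{proof}
Divide the circle into $\lceil1/\eps\rceil$ equal half-open arcs. One of them contains at most $\eps n$ eigenvalues of $a_2$, counted with multiplicity. Let $\lambda$ be its midpoint and $E$ the corresponding spectral projection of $a_2$. All other eigenvalues have distance at least $\eps$ from $\lambda$. Writing $\eta$ for the maximum in the statement, we get $\|(1-E)Y\|_2\le\eta/\eps$.

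The inequality of Araki and Yamagami \cite{AY81} states that $\||M|-|M'|\|_2\le\sqrt2\,\|M-M'\|_2$ for all matrices $M,M'$. We have $|a_1Y|=|Y|$ and $|YA|=A^*|Y|A$, and likewise for $b_2$ and $D$. So $\partial_{(A,D)}(|Y|)\le\sqrt2\eta$, and $\||Y|-\mu1\|_2\le\sqrt2\kappa\eta$ for $\mu=\tau(|Y|)$.

Let $Q$ be the projection onto $\ker(EY)$. Its rank is at least $\frac12\dim K$, and $\||Y|Q\|_2=\|(1-E)YQ\|_2\le\eta/\eps$. Therefore
\[\mu\sqrt{\tfrac12\dim K}\le\eta/\eps+\sqrt2\kappa\eta.\]
The claim follows from $\|Y\|_2\le\mu\sqrt{\dim K}+\sqrt2\kappa\eta$.
\end{proof}

We attach this representation by a twist along the curve $a_1$, as in \cite{Gol86}. Such a twist does not change the value of $R$.

\begin{proposition}\label{prop:attach}
For $0<\eps<1$ and $C\ge1$ there is a $\Lambda$ with the following property. Let $y$ be a tuple of size $n$, and let $S$ be an $a_1$-invariant, $C$-covering subspace of dimension $k\ge\eps n$. Then there is a $\Lambda$-expander tuple $\hat y$ of size $n+dk$ with
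\[R(\hat y)=R(y)\oplus1\qquad\text{and}\qquad\|\hat y_j-y_j\oplus1\|_2\le2\sqrt{dk}\quad\text{for all }j.\]
\end{proposition}

\begin{proof}
Let $V=\C^n$. Apply Lemma~\ref{lem:pair} to $a_1|_S$ to get $(A,D)$ on $K=\C^{dk}$, and choose $\lambda$ by Lemma~\ref{lem:perp}. There are a subspace $S'\subseteq K$ and a unitary $J\colon S\to S'$ with $Ja_1|_S=AJ$. Let $w$ be the unitary involution of $V\oplus K$ which equals $J$ on $S$, equals $J^{-1}$ on $S'$, and is the identity on $(S\oplus S')^\perp$. It commutes with $a_1\oplus A$.

Form the direct sum of $y$ and the tuple \eqref{eq:K}, and replace its entry $b_1\oplus1$ by $\hat b_1=(b_1\oplus1)w$. The resulting tuple $\hat y$ satisfies both displayed conditions.

It remains to prove expansion. Constants implied by $O(\cdot)$ will depend only on $\eps$ and $C$. Let
\[X=\begin{pmatrix}X_V&Y\\Y^*&X_K\end{pmatrix}\]
be Hermitian and put $\eta=\partial_{\hat y}(X)$. After subtracting a real scalar, we may assume $\tr X_K=0$. The entries $\hat a_1$, $\hat a_2$ and $\hat b_2$ are block diagonal. Hence $\|X_K\|_2\le\kappa\eta$, and $\|Y\|_2=O(\eta)$ by Lemma~\ref{lem:perp}. So $X_0=X_V\oplus0$ satisfies $\partial_{\hat y}(X_0)=O(\eta)$.

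The matrix $\hat b_1$ maps $S$ into $K$, which $X_0$ annihilates. Thus $[\hat b_1,X_0]P_S=\hat b_1X_0P_S$, and
\[\|X_VP_S\|_2=O(\eta).\]
Since $w-1$ is supported on $S\oplus S'$ and $X_0$ is Hermitian, this gives $\|[w,X_0]\|_2=O(\eta)$. As $b_1\oplus1=\hat b_1w$, we obtain $\|[b_1,X_V]\|_2=O(\eta)$. All other entries of $\hat y$ are block diagonal, so $\partial_y(X_V)=O(\eta)$.

The covering property now gives $\|X_V\|_2=O(\eta)$. Hence $\|X-\tau(X)1\|_2\le\|X\|_2=O(\eta)$.
\end{proof}

\section{The expander case}\label{sec:expander}

Flat expanders can be corrected by Newton's method. The derivative of $R$ is the one familiar from the smoothness of the representation variety \cite{Gol84}, and iterations of this kind appear in \cite{Kaz82,DGLT20}. To invert the derivative in the operator norm we first pass to the trace norm, by the Mazur map argument also used in \cite{EM24}.

We need the following case of Ricard's theorem \cite{Ric15}. There is an absolute constant $c_0$ such that, with $s(x)=\operatorname{sgn}(x)|x|^{1/2}$, all Hermitian matrices $Z,Z'$ of the same size satisfy
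\begin{equation}\label{eq:mazur}
\|s(Z)-s(Z')\|_2^2\le c_0\|Z-Z'\|_1.
\end{equation}
This is the $\frac12$-H\"older continuity of the Mazur map from trace class to Hilbert--Schmidt operators. By homogeneity, it extends from the unit ball to all matrices.

\begin{lemma}\label{lem:tracenorm}
If $y$ is a $\Lambda$-expander and $Z$ is Hermitian, then
\[\min_{\mu\in\R}\|Z-\mu1\|_1\le2c_0\Lambda^2\max_j\|[y_j,Z]\|_1.\]
\end{lemma}

\begin{proof}
Let $N$ be the size of $y$. After subtracting a median, $Z$ has at most $N/2$ positive and at most $N/2$ negative eigenvalues. Then $Y=s(Z)$ satisfies $|\tr Y|^2\le\frac N2\|Y\|_2^2$. Therefore
\[\|Z\|_1=\|Y\|_2^2\le2\|Y-\tau(Y)1\|_2^2\le2\Lambda^2\max_j\|Y-y_jYy_j^*\|_2^2.\]
Now apply \eqref{eq:mazur} with $Z'=y_jZy_j^*$.
\end{proof}

\begin{theorem}\label{thm:expander}
There are constants $c,C_1>0$, depending only on $g$, with the following property. If a tuple $y$ is a $\Lambda$-expander and is $f$-flat with $f\le c\Lambda^{-4}$, then there is a tuple $y'$ of the same size with $R(y')=1$ and $\|y'_j-y_j\|\le C_1\Lambda^2f$ for all $j$.
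\end{theorem}

\begin{proof}
Implied constants depend only on $g$.

\proofstep{The linear problem.}
Let $x=(a_1,b_1,\dots,a_g,b_g)$ be a $2\Lambda$-expander. For a family $\xi=(\alpha_1,\beta_1,\dots,\alpha_g,\beta_g)$ of Hermitian matrices, let $\|\xi\|$ be the largest of their norms, and put $xe^{i\xi}=(x_je^{i\xi_j})_j$. If $\|\xi\|\le1$, then
\begin{equation}\label{eq:taylor}
R(xe^{i\xi})=\big(1+iT\xi+O(\|\xi\|^2)\big)R(x)
\end{equation}
in the operator norm. Here, with $p_k=\prod_{l<k}a_lb_la_l^{-1}b_l^{-1}$,
\[T\xi=\sum_{k=1}^g\Ad(p_ka_k)(1-\Ad b_k)\alpha_k+\Ad(p_ka_kb_k)(1-\Ad a_k^{-1})\beta_k.\]
For Hermitian $Z$, put $Z_k=\Ad(p_ka_k)^{-1}Z$ and $Z'_k=b_k^{-1}Z_kb_k$. With respect to the trace pairing, the components of $T^*Z$ are $Z_k-Z'_k$ and $Z'_k-a_kZ'_ka_k^{-1}$.

Let $\eta$ be the sum of their trace norms. Then $\|[b_k,Z_k]\|_1\le\eta$ and $\|[a_k,Z_k]\|_1\le3\eta$. So $p_k^{-1}Zp_k=a_kZ_ka_k^{-1}$ commutes with $a_k$ and $b_k$ up to $7\eta$ in trace norm. As $p_k$ involves only earlier generators, induction on $k$ gives $\|[x_j,Z]\|_1=O(\eta)$ for all $j$.

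By Lemma~\ref{lem:tracenorm}, every Hermitian $F$ of trace zero therefore satisfies
\[|\tr(FZ)|\le\|F\|\min_\mu\|Z-\mu1\|_1=O(\Lambda^2\|F\|\eta).\]
By the Hahn--Banach theorem there is a $\xi$ with $T\xi=-F$ and $\|\xi\|=O(\Lambda^2\|F\|)$.

\proofstep{The iteration.}
Suppose in addition that $x$ is $f'$-flat with $f'\le f$. Then $F=-i\log R(x)$ has trace zero and norm at most $2f'$. With $\xi$ as above, \eqref{eq:taylor} gives
\[\|R(xe^{i\xi})-1\|=O(\Lambda^4f'^2),\]
which is at most $f'/2$ if $c$ is small. For small $c$ we also have $\|R-1\|<1$ along the path $xe^{is\xi}$, $0\le s\le1$. Hence $xe^{i\xi}$ is $f'/2$-flat.

Start from $y$ and repeat this step. The total displacement in the operator norm is $O(\Lambda^2f)$, which is at most $1/(4\Lambda)$ if $c$ is small. Every tuple $x$ within this distance of $y$ is a $2\Lambda$-expander, because
\[\partial_y(X)\le\partial_x(X)+\tfrac1{2\Lambda}\|X-\tau(X)1\|_2.\]
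So the iteration continues indefinitely, and it converges to the required $y'$.
\end{proof}

\section{Flexible stability of surface groups}\label{sec:main}

It remains to find small covering subspaces that are invariant under $a_1$. The next lemma is of the type found in \cite{BDM14}.

\begin{lemma}\label{lem:select}
Let $e_1,\dots,e_n$ be an orthonormal basis of $\C^n$, and let $B$ be a subspace of dimension $r\ge1$. Then some subspace $S$ spanned by at most $12r$ of the $e_i$ satisfies $\|P_Sv\|^2\ge\frac r{27n}\|v\|^2$ for all $v\in B$.
\end{lemma}

\begin{proof}
We use the theorem of Batson, Spielman and Srivastava \cite[Theorem~3.1]{BSS12}. Given vectors $u_j$ in a Euclidean space of dimension $p$, there are weights $s_j\ge0$, at most $4p$ of them non-zero, such that
\[\sum_j(u_j,u)^2\le\sum_js_j(u_j,u)^2\le9\sum_j(u_j,u)^2\quad\text{for all }u.\]
Regard $B$ as a Euclidean space of dimension $2r$, and list the vectors $P_Be_i$ and $\sqrt{-1}\,P_Be_i$ as $f_1,\dots,f_{2n}$. Apply the theorem to $u_j=(f_j,\delta_{j\bmod r})\in B\oplus\R^r$, where the $\delta_k$ form the standard basis of $\R^r$.

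Taking $u=(0,\delta_k)$ shows that $s_j\le9\lceil2n/r\rceil\le27n/r$ for all $j$. Let $S$ be spanned by those $e_i$ for which one of the two associated weights is non-zero. Taking $u=(v,0)$ gives
\[\|v\|^2=\sum_j(f_j,v)^2\le\frac{27n}r\|P_Sv\|^2.\qedhere\]
\end{proof}

An asymptotic representation defines a homomorphism $\pi$ from $\Gamma_g$ to the unitary group of the tracial ultraproduct $\cM=\prod_\omega M_{n_\nu}(\C)$. We call the finite von Neumann algebra $\cN=\pi(\Gamma_g)''$ its \textbf{limit algebra}. Equivalent sequences have the same limit algebra.

Recall that projections and unitaries of $\cM$ lift to sequences of projections and unitaries. Also, a $*$-homomorphism from a finite dimensional $C^*$-algebra to $\cM$ lifts to a sequence of $*$-homomorphisms, not necessarily unital; see for instance \cite{HL09}.

\begin{proposition}\label{prop:cover}
Let $(y^\nu)$ be an asymptotic representation whose limit algebra is of type $\mathrm{II}_1$, and let $0<\eps<1$. Then there is a $C$ such that almost every $y^\nu$ has an $a_1$-invariant, $C$-covering subspace $S$ with $\eps n_\nu\le\dim S\le27\eps n_\nu$.
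\end{proposition}

\begin{proof}
Choose $m$ with $\sqrt{3\eps/m}\le\eps^2/8$, and put $\eta=\eps^2/64$. Being of type $\mathrm{II}_1$, the algebra $\cN$ contains a unital copy of $M_m(\C)$. Let $W_1,\dots,W_{m^2}$ be the products of powers of the clock and shift matrices in this copy. Averaging over conjugation by them sends each element of $M_m(\C)$ to its normalised trace. Choose finite linear combinations $x_l$ of words in the generators such that $\pi(x_l)$ is within $\eta$ of $W_l$ in $L^2(\cN)$.

Lift the copy of $M_m(\C)$ to $*$-homomorphisms $\varphi_\nu$. We drop the index $\nu$, and write $v_l=\varphi(W_l)$ and $q=\varphi(1)$. For almost all $\nu$ we have
\[\|x_l(y)-v_l\|_2\le2\eta\sqrt n,\qquad\|1-q\|_1\le\eps n/8,\qquad\eps n\ge1.\]
Fix such a $\nu$ and an orthonormal eigenbasis $(e_i)$ of $a_1$.

\proofstep{Covering most of the space.}
Let $\Phi(X)=m^{-2}\sum_lv_lXv_l^*$, so that $\Phi(1)=q$. On the range $\C^m\otimes\C^s$ of $q$, the matrix $\Phi(e_ie_i^*)$ has the form $m^{-1}1\otimes\rho$ with $\rho\ge0$ and $\tr\rho\le1$. Hence $\|\Phi(e_ie_i^*)\|_2^2\le1/m$.

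Select each $e_i$ independently with probability $\eps$, and let $S_1$ be the span of those selected. The expectation of $\dim S_1$ is $\eps n$, and that of $\|\Phi(P_{S_1})-\eps q\|_2^2$ is at most $\eps n/m$. By Markov's inequality we can choose $S_1$ with
\[\dim S_1\le3\eps n,\qquad\|\Phi(P_{S_1})-\eps q\|_2^2\le3\eps n/m.\]
Put $Z=m^{-2}\sum_lx_l(y)P_{S_1}x_l(y)^*$. The Cauchy--Schwarz inequality gives $\|Z-\Phi(P_{S_1})\|_1\le8\eta n$, and so
\[\|Z-\eps1\|_1\le8\eta n+n\sqrt{3\eps/m}+\eps^2n/8\le\eps^2n/2.\]
Thus at most $\eps n$ eigenvalues of $Z$ are smaller than $\eps/2$. Let $B$ be spanned by eigenvectors for the $r=\lceil\eps n\rceil$ smallest eigenvalues. Then $Z\ge\frac\eps2(1-P_B)$.

\proofstep{Covering the rest.}
Let $S_2$ be the subspace which Lemma~\ref{lem:select} provides for $B$. It has dimension between $r$ and $12r\le24\eps n$. So $S=S_1+S_2$ is $a_1$-invariant and has dimension in the required range. Every vector $v$ satisfies
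\begin{align*}
\|(1-P_B)v\|^2&\le(2/\eps)\langle Zv,v\rangle,\\
\|P_Bv\|&\le\sqrt{27/\eps}\,\big(\|P_Sv\|+\|(1-P_B)v\|\big).
\end{align*}
Hence $1\le C'(Z+P_S)$ for a constant $C'$ depending only on $\eps$. For Hermitian $X$, it follows that
\[\|X\|_2^2\le C'\Big(\|XP_S\|_2^2+\max_l\|Xx_l(y)P_S\|_2^2\Big).\]
Finally, $Xx_l(y)P_S=x_l(y)XP_S-[x_l(y),X]P_S$. The $x_l$ are fixed combinations of words, so $\|x_l(y)\|\le C''$ and $\|[x_l(y),X]\|_2\le C''\partial_y(X)$, with $C''$ independent of $\nu$. This proves the covering property.
\end{proof}

\begin{theorem}\label{thm:correctable}
Every asymptotic representation of $\Gamma_g$, where $g\ge2$, is correctable.
\end{theorem}

\begin{proof}
We distinguish cases according to the limit algebra $\cN$.

\proofstep{Case of type $\mathrm{I}$:}
Here $\cN=\bigoplus_kM_k(\C)\otimes L^\infty(\Omega_k)$, and on the $k$-th summand $\pi$ is given by a measurable map from $\Omega_k$ to the compact space $\Hom(\Gamma_g,\U(k))$. For finitely many $k$, approximate this map by one with finitely many values in the same space. On the remaining summands use the trivial representation.

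Given $\eps>0$, this produces a homomorphism $\pi'$ into the unitary group of a finite dimensional subalgebra of $\cN$, which is within $\eps/2$ of $\pi$ in $L^2(\cN)$ on the generators. Lift this subalgebra, and let $\Gamma_g$ act trivially on the orthogonal complement of the support of each lift. For almost all $\nu$, the result is an $\eps$-correction of $y^\nu$.

\proofstep{Case of type $\mathrm{II}_1$:}
By Proposition~\ref{prop:flat} we may assume that $y^\nu$ is $f_\nu$-flat with $f_\nu\to0$. Let $0<\eps<1$. Propositions~\ref{prop:cover} and~\ref{prop:attach} give a $\Lambda$, independent of $\nu$, and for almost all $\nu$ a $\Lambda$-expander $\hat y^\nu$ of size at most $(1+27d\eps)n_\nu$ with
\[\|\hat y^\nu_j-y^\nu_j\oplus1\|_2\le2\sqrt{27d\eps n_\nu}.\]
Since $R(\hat y^\nu)=R(y^\nu)\oplus1$, this tuple is still $f_\nu$-flat. For almost all $\nu$, Theorem~\ref{thm:expander} therefore yields an exact solution within $C_1\Lambda^2f_\nu=o(1)$ of $\hat y^\nu$ in the operator norm. As $d$ is an absolute constant and $\eps$ is arbitrary, $(y^\nu)$ is correctable.

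\proofstep{General case:}
There is a central projection $z\in\cN$ such that $\cN z$ is of type $\mathrm I$ and $\cN(1-z)$ is of type $\mathrm{II}_1$. We may assume $0<\tau(z)<1$. Lift $z$ to projections $z_\nu$. Then lift the images of the generators in $z\cM z$ and in $(1-z)\cM(1-z)$ to unitaries on the ranges of $z_\nu$ and $1-z_\nu$.

This gives two asymptotic representations with limit algebras $\cN z$ and $\cN(1-z)$, whose direct sum is equivalent to $(y^\nu)$. Both are correctable by the previous cases, and hence so is $(y^\nu)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that it fails for some $\eps>0$. Then there are tuples $y^\nu$ of sizes $n_\nu$ with $\|R(y^\nu)-1\|_2\le\sqrt{n_\nu}/\nu$ which have no $\eps$-correction. If $n_\nu$ is constant for almost all $\nu$, then by compactness the $y^\nu$ converge to an exact solution, which is a contradiction. Otherwise $n_\nu\to\infty$, and we contradict Theorem~\ref{thm:correctable}.
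\end{proof}

\begin{remark}
It follows that whenever $\pi$ is a homomorphism from $\Gamma_g$ to the unitary group of a tracial ultraproduct of matrix algebras, $\tau\circ\pi$ is a pointwise limit of normalised characters of finite dimensional unitary representations.
\end{remark}

\begin{remark}
The second handle of the surface enters through \eqref{eq:K}, where it provides both the parameter $\lambda$ and the partner $D$ of $A$. The size of the tuple is increased only in Lemma~\ref{lem:cut} and Proposition~\ref{prop:attach}. One cannot simply delete $dk$ dimensions first to make room, since Theorem~\ref{thm:expander} needs a defect that is small in terms of $\Lambda$, and $\Lambda$ grows as $k/n$ decreases.
\end{remark}

\begin{thebibliography}{DGLT20}

\bibitem[AY81]{AY81} H.~Araki and S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981).

\bibitem[BDM14]{BDM14} C.~Boutsidis, P.~Drineas and M.~Magdon-Ismail, \emph{Near-optimal column-based matrix reconstruction}, SIAM J. Comput. 43 (2014).

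\bibitem[Ber71]{Ber71} I.~D.~Berg, \emph{An extension of the Weyl--von Neumann theorem to normal operators}, Trans. Amer. Math. Soc. 160 (1971).

\bibitem[BK26]{BK26} M.~Bansil and I.~Kachkovskiy, \emph{On almost commuting matrices with respect to the normalized Hilbert--Schmidt norm}, arXiv:2608.31000.

\bibitem[BL20]{BL20} O.~Becker and A.~Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020).

\bibitem[BSS12]{BSS12} J.~Batson, D.~A.~Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

\bibitem[DGLT20]{DGLT20} M.~De~Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020).

\bibitem[Eck18]{Eck18} S.~Eckert, \emph{Tame hereditary path algebras and amenability}, arXiv preprint (2018).

\bibitem[EL89]{EL89} R.~Exel and T.~Loring, \emph{Almost commuting unitary matrices}, Proc. Amer. Math. Soc. 106 (1989).

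\bibitem[Ele17]{Ele17} G.~Elek, \emph{Infinite dimensional representations of finite dimensional algebras and amenability}, Math. Ann. 369 (2017).

\bibitem[EM24]{EM24} F.~Escudero Guti\'errez and G.~Muguruza, \emph{All $S_p$ notions of quantum expansion are equivalent}, preprint (2024).

\bibitem[FW26]{FW26} F.~Fournier-Facio and R.~Willett, \emph{The local lifting property and property FD for countable groups}, preprint (2026).

\bibitem[Gle10]{Gle10} L.~Glebsky, \emph{Almost commuting matrices with respect to normalized Hilbert--Schmidt norm}, arXiv:1002.3082.

\bibitem[Gol84]{Gol84} W.~M.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gol86]{Gol86} W.~M.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[Has07]{Has07} M.~B.~Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).

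\bibitem[HL09]{HL09} D.~Hadwin and W.~Li, \emph{A note on approximate liftings}, Oper. Matrices 3 (2009).

\bibitem[HS18]{HS18} D.~Hadwin and T.~Shulman, \emph{Stability of group relations under small Hilbert--Schmidt perturbations}, J. Funct. Anal. 275 (2018).

\bibitem[Kaz82]{Kaz82} D.~Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. 43 (1982).

\bibitem[LLM25]{LLM25} N.~Lazarovich, A.~Levit and Y.~Minsky, \emph{Surface groups are flexibly stable}, J. Eur. Math. Soc. 27 (2025).

\bibitem[LS26]{LS26} A.~Lubotzky and G.~Salomon, \emph{$\Z^2$ is flexibly stable in the operator norm}, arXiv:2607.17578.

\bibitem[Pis14]{Pis14} G.~Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. 16 (2014).

\bibitem[Ric15]{Ric15} \'E.~Ricard, \emph{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. 104 (2015).

\bibitem[Voi83]{Voi83} D.~Voiculescu, \emph{Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) 45 (1983).

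\end{thebibliography}

\end{document}
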